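\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cx}{\mathrm{cx}}

\title[Weak approximation in bounded degree]{The Grunwald problem and weak approximation in bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth projective rationally connected variety $X$ over a number field $K$ satisfies weak approximation in bounded degree: local points at any finite set $S$ of places can be approximated by all conjugates of a point defined over an extension of degree $d$ that is totally split at $S$, where $d$ depends only on the dimension and the degree of $X$. For every sufficiently large $d$, we show that the Chow group of zero-cycles is the only obstruction to such an approximation. In particular, for every finite group $G$ there is an integer $d$ such that every Grunwald problem for $G$, tame or wild, has a solution over a totally split extension of degree $d$.

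\medskip
\noindent{\bf MSC classes (2020):} 14G12, 14M22, 12F12, 14C25.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a number field and $G$ a finite group. The Grunwald problem asks for a Galois extension of $K$ with group $G$ whose completions are prescribed at a finite set $S$ of places. Demarche, Lucchini Arteche and Neftin \cite{DLN} asked whether it has a solution whenever $S$ avoids the primes dividing $|G|$. They proved this for iterated semidirect products of abelian groups, and gave counterexamples at the excluded primes. The answer is now known to be positive for supersolvable groups by Harpaz and Wittenberg \cite{HW20}, for solvable groups by Demeio \cite{Dem}, and for certain groups built from $A_5$ and symmetric groups by Boughattas and Neftin \cite{BN}.

These results are cases of Colliot-Th\'el\`ene's conjecture \cite{CT}, according to which the rational points of a smooth projective rationally connected variety $X$ are dense in its Brauer--Manin set. For the Grunwald problem, $X$ is a compactification of $\SL_m/G$. For a general $X$, and for a general $G$, approximation is known only after the ground field is enlarged. An extension that is totally split at $S$ leaves the local conditions unchanged, which leads to the following notion.

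\bigskip
\noindent{\bf Approximation in degree $d$.} A family $(x_v)\in\prod_{v\in S}X(K_v)$ is \emph{approximable in degree $d$} if, for all neighbourhoods $U_v\subset X(K_v)$ of the $x_v$, there are a field extension $L/K$ of degree $d$, totally split at $S$, and a point of $X(L)$ whose image in $X(L_w)=X(K_v)$ lies in $U_v$ for every $v\in S$ and \emph{every} $w\mid v$.
\bigskip

For $d=1$ this is ordinary weak approximation. Moret-Bailly's theorem \cite{MB89} provides such an $L$ on any smooth geometrically integral variety, but with a degree that depends on $S$ and on the $U_v$. It yields the potential solution of the Grunwald problem \cite{MB90}, \cite[Prop.~3.2]{Cal}. The dependence cannot be removed in general: on an elliptic curve $E$ with $E(K)$ finite, a point $x_v$ that is approximable in degree $d$ satisfies $dx_v\in E(K)$.

We prove that it can be removed for every rationally connected variety.

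\subsection{Main results}

\begin{thm}\label{thm:A}
For all $n,\delta\geq1$ there is an integer $d$ with the following property. Let $X$ be a smooth projective rationally connected variety of dimension $n$ and degree $\delta$ over a number field $K$. Then, for every finite set $S$ of places, every element of $\prod_{v\in S}X(K_v)$ is approximable in degree $d$.
\end{thm}

By the boundedness of Fano varieties \cite{KMM}, a single $d$ works for all smooth Fano varieties of a given dimension over all number fields. The second result decides approximability in each large degree.

\begin{thm}\label{thm:B}
Let $X$ be a smooth projective rationally connected variety over a number field $K$. There is an integer $d_0$ such that, for every $d\geq d_0$, every nonempty finite $S$ and every $(x_v)\in\prod_{v\in S}X(K_v)$, the following are equivalent:
\begin{enumerate}
\item $(x_v)$ is approximable in degree $d$;
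\item some class in $\CH_0(X)$ restricts to the class of $dx_v$ in $\CH_0(X_{K_v})$ for all $v\in S$.
\end{enumerate}
\end{thm}

The local classes that come from $\CH_0(X)$ are predicted by the conjecture $(E)$ of Colliot-Th\'el\`ene, Sansuc, Kato and Saito, see \cite[Conj.~1.2]{HW20}. This conjecture is known in many cases where its analogue for rational points is open. These include conic bundles over $\PP^1$ and many other fibrations \cite{Sal,HW16}, and all homogeneous spaces of linear groups \cite{HW20}.

\begin{cor}\label{cor:C}
Let $X$ and $d_0$ be as in Theorem \ref{thm:B}, and let $d\geq d_0$.
\begin{enumerate}
\item If $X$ has a zero-cycle of degree $1$, there is a finite set $T$ of places such that every element of $\prod_{v\in S}X(K_v)$ is approximable in degree $d$ whenever $S\cap T=\emptyset$.
\item If $X$ satisfies $(E)$, every point of the Brauer--Manin set is approximable in degree $d$ at every finite set of places.
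\end{enumerate}
\end{cor}

For the Grunwald problem we obtain a statement with no restriction on the group or on the places.

\begin{thm}\label{thm:D}
For every finite group $G$ there is an integer $d$ with the following property. Let $K$ be a number field, $S$ a finite set of places, and $\phi_v:\Gal(K_v)\to G$, $v\in S$, continuous homomorphisms. Then there are an extension $L/K$ of degree $d$, totally split at $S$, and an epimorphism $\Gal(L)\to G$ whose restriction at every place above $v\in S$ is conjugate to $\phi_v$.

If $K$ is fixed and $S$ contains no finite place dividing $|G|$, the same holds for every $d\geq d_0(G,K)$.
\end{thm}

\subsection{The method and its limits}
As in \cite{MB89} and in work on zero-cycles since \cite{Sal}, the point is found in a linear system on a curve $C$ mapping to $X$. One needs a global divisor class close to prescribed local classes. Moret-Bailly fixes $C$ and takes high multiples in a compact group, and this makes the degree grow. We instead use rational curves to construct global zero-cycles of bounded degree whose difference is close to the required local cycle (Section \ref{sec:limit}). Only afterwards do we choose $C$, of bounded genus, through these cycles. Choosing a number field so as to match given local algebras is a device also used by Liang \cite{Lia}. Related work on symmetric powers \cite{ChZ,LLZ,CaZ} computes their Brauer--Manin obstruction, or deduces approximation on them from approximation for rational points of $X$. We make no assumption on the rational points of $X$.

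The degrees obtained are large, and the field $L$ varies with the local data. The results therefore do not settle Colliot-Th\'el\`ene's conjecture or the question of \cite{DLN}. These concern $d=1$ and would imply a solution of the inverse Galois problem.

\section{Preliminaries}

\subsection{Notation}
Throughout, $X$ is a smooth, geometrically integral, rationally connected closed subvariety of a projective space over $K$, of dimension $n\geq1$ and degree $\delta$. We fix a smooth zero-dimensional linear section $z_0\subset X$, which has degree $\delta$. The set $S$ is finite and nonempty, and $X_v=X_{K_v}$.

Over a field of characteristic zero, effective zero-cycles of degree $j$ are the rational points of $\Sym^jX$. A zero-cycle is rationally trivial if and only if it equals $F(0)-F(\infty)$ for some morphism $F:\PP^1\to\Sym^jX$. For a complex point $x$ of a real variety, we write $[x]$ for the real zero-cycle $x+\bar x$.

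\subsection{Complexity}
Let $B$ be a scheme of finite type over a field of characteristic zero. By Noetherian induction, $B$ is a finite disjoint union of locally closed subschemes $B_i$, each finite \'etale of some degree $\delta_i$ over a nonempty open subset of an affine space. We denote by $\cx(B)$ the least possible value of $\sum\delta_i$. If $B$ is nonempty, it has a closed point of degree at most $\cx(B)$.

The complexity is bounded on the fibres of any morphism $\mathcal B\to H$ of $\Q$-schemes of finite type, over all field-valued points of $H$. Indeed, the same induction divides $\mathcal B$ into finitely many pieces, each finite \'etale over an open subset of an affine space over a locally closed subscheme of $H$.

\subsection{Rational curves}
A morphism $f:\PP^1\to X$ \emph{joins} $f(0)$ to $f(\infty)$. It is \emph{very free} if $f^*T_X$ is ample, and then the evaluation map $f\mapsto(f(0),f(\infty))$ is smooth at $f$. We use three theorems.
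\begin{itemize}
\item[(R1)] Over an algebraically closed extension of $K$, any two points of $X$ are joined by a rational curve \cite[IV.3.9]{Kol96}.
\item[(R2)] Every point of $X(K_v)$ is $f(0)$ for a very free curve $f$ over $K_v$, and $R$-equivalence classes in $X(K_v)$ are open \cite[Thm.~1.4, Cor.~1.5]{Kol99}.
\item[(R3)] For every field $k\supset K$ and any two points of $X(k)$, there is a family of very free curves joining them that is parametrized by a geometrically irreducible $k$-variety \cite[Thm.~16]{KS}. (Passing to $X\times\PP^2$ and projecting, one may assume that the points are distinct and that $n\geq3$.)
\end{itemize}

\begin{lem}\label{lem:bounded}
There are an integer $a$, a finite set $T$ of places containing the archimedean ones, and finite sets $\Xi_v\subset X(K_v)$ for $v\in T$, such that:
\begin{enumerate}
\item for $v\notin T$ and $k/K_v$ finite, any two points of $X(k)$ are joined by a rational curve over $k$ of degree at most $a$;
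\item for $v\in T$, every point of $X(K_v)$ is joined to a point of $\Xi_v$ by a rational curve over $K_v$ of degree at most $a$.
\end{enumerate}
\end{lem}

\begin{proof}
By (R3) and Noetherian induction, $X\times X$ has a finite stratification such that each stratum carries a family of very free curves, with geometrically irreducible fibres, joining the two given points. Spread this out over the $T$-integers for a large $T$. Enlarge $T$ so that the Lang--Weil estimates give a rational point on each fibre over each finite extension of a residue field. The reductions of two points of $X(k)$ are then joined by a very free curve of bounded degree. As the evaluation map is smooth, Hensel's lemma gives (1).

Let $v\in T$ and $x\in X(K_v)$, and choose $f$ as in (R2). By smoothness, every point near $x$ is joined to $f(\infty)$ by a curve of the same degree as $f$. Since $X(K_v)$ is compact, (2) follows.
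\end{proof}

\section{Limit cycles}\label{sec:limit}

\begin{defi}
A \emph{limit cycle} of degree $j$ is a family $e=(e_v)_{v\in S}$ in the closure of $\Sym^jX(K)$ in $\prod_{v\in S}\Sym^jX(K_v)$.
\end{defi}

Effective zero-cycles on $X$ are limit cycles. Each $K_v$ has finitely many \'etale algebras $A$ of degree $j$, and each $X(A)$ is compact. Passing to a subsequence, we can therefore represent any limit cycle by points $y_v\in X(A_v)$, with $A_v$ \'etale over $K_v$, such that:
\begin{equation}\label{eq:rep}
\parbox{0.84\textwidth}{there are \'etale $K$-algebras $A$, with isomorphisms $A\otimes K_v\cong A_v$, and points of $X(A)$ arbitrarily close to $y_v$ for all $v\in S$.}
\end{equation}
The algebra $A$ varies with the precision.

The next lemma realizes local rational equivalences by global cycles. Its bound does not depend on $S$.

\begin{lem}\label{lem:pad}
Let $B$ be a $K$-scheme of finite type, let $F:B\times\PP^1\to\coprod_{0\leq j\leq k}\Sym^jX$ be a morphism, and let $b_v\in B(K_v)$ for $v\in S$. There are limit cycles $e^0$ and $e^\infty$ of degree at most $k\,\cx(B)$ such that
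\[e^0_v-e^\infty_v=F(b_v,0)-F(b_v,\infty)\qquad\text{for all }v\in S.\]
If all the cycles $F(b,\infty)$ are supported on $z_0$, then $e^\infty$ can be taken to be an effective cycle on $X$ supported on $z_0$.
\end{lem}

\begin{proof}
Choose a partition $B=\bigsqcup B_i$ computing $\cx(B)$, with finite \'etale maps $p_i:B_i\to V_i$ to open subsets of affine spaces. For each $i$ and $v$ choose $u_{i,v}\in V_i(K_v)$, equal to $p_i(b_v)$ if $b_v$ lies in $B_i$. Let $A_v$ be the algebra of $\bigsqcup_ip_i^{-1}(u_{i,v})$, and let $\beta_v\in B(A_v)$ be the tautological point. The point $b_v$ corresponds to a factor $K_v$ of $A_v$. Define $t_v\in\PP^1(A_v)$ to be $0$ on this factor and $\infty$ on the others.

Let $e^0_v$ and $e^\infty_v$ be the traces from $A_v$ to $K_v$ of the cycles $F(\beta_v,t_v)$ and $F(\beta_v,\infty)$. Their difference and their degrees are as required.

Take $u_i\in V_i(K)$ close to all the $u_{i,v}$, and let $A$ be the algebra of $\bigsqcup_ip_i^{-1}(u_i)$. By the implicit function theorem, there are isomorphisms $A\otimes K_v\cong A_v$ under which the tautological point $\beta\in B(A)$ is close to $\beta_v$. Take $t\in\PP^1(A)$ close to all the $t_v$. The traces of $F(\beta,t)$ and $F(\beta,\infty)$ then approximate $e^0$ and $e^\infty$. The last assertion holds because only finitely many effective cycles of a given degree are supported on $z_0$.
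\end{proof}

\begin{pro}\label{pro:limit}
There are integers $N$ and $c_0$, depending only on $n$ and $\delta$, with $\delta\mid N$, such that each of the following families has the form $e-w$. Here $e$ is a limit cycle, $w$ is an effective cycle on $X$ supported on $z_0$, and both have degree at most $c_0$.
\begin{enumerate}
\item The family $(Nx_v-(N/\delta)z_0)_{v\in S}$, for any $x_v\in X(K_v)$.
\item The family equal to $[x'_v]-[y_v]$ at the real places of $S$ and to $0$ at the others, for any $x'_v\in X_v(\CC)$ and $y_v\in z_0(\CC)$.
\end{enumerate}
Moreover, the cycles in {\rm(1)} are rationally trivial.
\end{pro}

\begin{proof}
The linear span of $X$ has dimension less than $n+\delta$, and rational connectedness is open and closed in smooth projective families in characteristic zero. Hence the pairs $(X,z_0)$ with given $n$ and $\delta$ are parametrized by a $\Q$-scheme of finite type. In this proof, ``bounded'' means bounded in terms of $n$ and $\delta$.

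By (R1) and Noetherian induction, there is a bounded $a$ such that any two geometric points of $X$ are joined by a curve of degree at most $a$. Let $Y$ be the $K$-scheme of morphisms $f:\PP^1\to X$ of degree at most $a$ with $f(\infty)\in z_0$. The fibres of the evaluation map $Y\to X\times z_0$ are nonempty, and their complexity is at most a bounded integer $h$. Put $N=\delta\cdot h!$, where we take $h\geq2$. Let $B=\coprod_{0\leq j\leq N}\Sym^jY$ and $F(\sum f_i,t)=\sum f_i(t)$. The complexity of $B$ is bounded, and all $F(b,\infty)$ are supported on $z_0$.

By Lemma \ref{lem:pad}, it remains to choose the points $b_v$. For (1), choose for each closed point $y$ of $z_0\otimes K_v$ an effective zero-cycle of degree $h!$ over $K_v(y)$ in the fibre above $(x_v,y)$. Let $b_v$ be the sum of these cycles. Then $F(b_v,0)=Nx_v$ and $F(b_v,\infty)=h!\,z_0$. For (2), take $b_v=[f]$ at a real place, where $f\in Y(\CC)$ joins $x'_v$ to $y_v$, and take the empty cycle elsewhere.
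\end{proof}

\section{Totally split divisors}
We need divisors on a local curve that consist of rational points close to a given point. At finite places they come from sets with vanishing power sums, which we build by a product construction in the style of Prouhet.

\begin{lem}\label{lem:power}
Let $k\geq1$, $s=k^2+2$ and $d\geq s^k(s+1)^k$. For every prime $p$ there is a set $Y$ of $d$ distinct elements of $\Q_p^*$ with $\sum_{y\in Y}y^j=0$ for $1\leq j\leq k$.
\end{lem}

\begin{proof}
Start from $Y_0=\{1\}$. Suppose that $Y_{j-1}$ has $s^{j-1}$ elements and that its first $j-1$ power sums vanish. A diagonal form of degree $j$ in more than $j^2$ variables has a nontrivial zero over $\Q_p$ \cite{DL}. The projective hypersurface $c_1^j+\dots+c_s^j=0$ is smooth and geometrically irreducible, so its $\Q_p$-points are Zariski dense. As $s\geq3$, it lies in no hyperplane $c_i=\lambda c_{i'}$ with $i\neq i'$. We can thus choose a point on it such that all $c_i$ are nonzero and the sets $c_iY_{j-1}$ are disjoint. Their union $Y_j$ has $s^j$ elements, and its first $j$ power sums vanish.

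This gives a solution with $s^k$ elements, and likewise one with $(s+1)^k$ elements. These two numbers are coprime, so $d$ is a nonnegative integral combination of them. Take a disjoint union of rescaled copies of the two solutions.
\end{proof}

\begin{lem}\label{lem:nonreal}
For every $g$ there is an integer $d(g)$ with the following property. Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $K_v$, where $v$ is not real. Let $P\in C(K_v)$ and $d\geq d(g)$. Then every neighbourhood of $P$ in $C(K_v)$ contains $d$ distinct points whose sum is linearly equivalent to $dP$.
\end{lem}

\begin{proof}
Put $k=2g+1$. Take $d(g)$ and $Y$ from Lemma \ref{lem:power}; if $v$ is complex, take $Y=\mu_d$. By Newton's identities,
\[\chi(\theta):=\prod_{y\in Y}(\theta-y)=\theta^d+\sum_{k<j\leq d}a_j\theta^{d-j}.\]
Let $t$ be a local parameter at $P$. By Riemann--Roch, for each $j>k$ there is a function $\psi_j$, regular away from $P$, with $\psi_j=t^{-j}+O(t^{-k})$. For $\varepsilon\in K_v^*$, the function
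\[\varphi_\varepsilon=1+\sum_{k<j\leq d}a_j\varepsilon^j\psi_j\]
has polar divisor $dP$. Substituting $t=\varepsilon\theta$ gives $\theta^d\varphi_\varepsilon=\chi(\theta)+O(\varepsilon)$, as convergent power series on any fixed disc. The roots of $\chi$ are simple and rational. For small $\varepsilon$, the function $\varphi_\varepsilon$ therefore has $d$ distinct rational zeros, at $t=\varepsilon(y+o(1))$ for $y\in Y$.
\end{proof}

This argument fails over $\R$, where a sum of nonzero squares cannot vanish. There we correct the divisor class by a large multiple of a divisor with small support.

\begin{lem}\label{lem:real}
Let $C$ be a smooth projective geometrically connected curve over $\R$, and let $J$ be the identity component of the group of real points of its Jacobian. Let $O\subset J$ and $W\subset C(\CC)$ be nonempty open sets, and let $Q''\in C(\CC)$. For every sufficiently large integer $R$ there is a point $Q'\in W$ with $R([Q']-[Q''])\in O$.
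\end{lem}

\begin{proof}
We may assume that $W$ is a coordinate disc. Since $C(\CC)$ is connected, $[Q]-[Q'']$ lies in the compact torus $J$ for every $Q$. A nontrivial character of $J$ takes on this class the value $\exp(2\pi i\varphi(Q))$, where $\varphi$ is the real part of a primitive on $W$ of a nonzero holomorphic differential. The gradient of $\varphi$ has isolated zeros, so $\varphi$ sends the area measure to an absolutely continuous measure. By the Riemann--Lebesgue lemma, the integral of $\exp(2\pi iR\varphi)$ over $W$ tends to $0$. By Weyl's criterion, the images of the area measure under $Q\mapsto R([Q]-[Q''])$ become equidistributed in $J$.
\end{proof}

\section{Approximation in bounded degree}
The following proposition turns combinations of limit cycles into points. The coefficients of the combination may be arbitrarily large.

\begin{pro}\label{pro:main}
For every $c\geq1$ there is an integer $d_1=d_1(n,\delta,c)$ with the following property. Let $d\geq d_1$ and $(x_v)\in\prod_{v\in S}X(K_v)$. Suppose that there are integers $n_i$, and limit cycles $e^i$ whose degrees add up to at most $c$, such that
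\[\sum_in_ie^i_v=dx_v\qquad\text{for all }v\in S.\]
Then $(x_v)$ is approximable in degree $d$.
\end{pro}

\begin{proof}
Fix open neighbourhoods $U_v$ of the $x_v$. With $c_0$ as in Proposition \ref{pro:limit}, put
\[c_1=c+4c_0,\qquad M=c_1(c+\delta).\]
Let $d_1$ be larger than $2g$ and $d(g)$ for all $g\leq M\delta^3$. We proceed in four steps.

\subsection*{Step 1: A family of curves of bounded genus}
Let $\Sigma_v$ be the set of closed points of $X_v$ that lie on $z_0$ or in the support of some $e^i_v$. It contains $x_v$ and has degree at most $c+\delta$.

Choose a general linear projection $\pi:X\to\PP^n$ over $K$. It is finite of degree $\delta$. By Bertini's theorem, its branch hypersurface $\Delta$ avoids all the $\pi(\Sigma_v)$. The preimage of a general line is a smooth curve of degree $\delta$, hence of genus at most $(\delta-1)(\delta-2)/2$, so $\deg\Delta\leq\delta^2$. Choose the hyperplane at infinity so that it avoids the $\pi(\Sigma_v)$ and is not contained in $\Delta$.

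Consider the affine space of polynomial maps $\gamma:\A^1\to\A^n$ of degree at most $M$. If $\gamma$ has degree $M$, extend it to $\PP^1$ and put $C_\gamma=\PP^1\times_{\PP^n}X$. This scheme is geometrically connected by the Fulton--Hansen theorem \cite{FH}. Let $\mathcal U$ be the open set of those $\gamma$ for which $C_\gamma$ is a smooth curve. We obtain a smooth projective family $\mathcal C\to\mathcal U$. A general $C_\gamma\to\PP^1$ has degree $\delta$ and at most $M\delta^2$ branch points, so the genus $g$ of the family is at most $M\delta^3$.

For $y\in\Sigma_v$, choose a generator $\alpha_y$ of $K_v(y)$ over $K_v$, in such a way that the $\alpha_y$ define distinct closed points of $\A^1_{K_v}$. Impose the conditions
\begin{equation}\label{eq:flat}
\gamma(\alpha_y+t)\equiv\pi(y)\pmod{t^{c_1}}\qquad(y\in\Sigma_v).
\end{equation}
They prescribe each coordinate of $\gamma$ modulo a polynomial of degree at most $M$. Their solutions therefore form an affine space over $K_v$, on which the leading coefficient is arbitrary, and so is the value at any given point of $\A^1$ other than the $\alpha_y$.

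For a general solution, $C_\gamma$ is smooth. Above the $\alpha_y$ and $\infty$, this holds because $\gamma$ avoids $\Delta$ there. Elsewhere the evaluation map is smooth, so the total space of the $C_\gamma$ is smooth, and generic smoothness applies.

Fix a solution $\gamma_v\in\mathcal U(K_v)$ and put $C_v=C_{\gamma_v}$. Each $y\in\Sigma_v$ lifts to the closed point $\tilde y=(\alpha_y,y)$ of $C_v$, which has the same residue field. Extending $y\mapsto\tilde y$ additively, we get
\begin{equation}\label{eq:lift}
\sum_in_i\tilde e^i_v=d\tilde x_v.
\end{equation}

\subsection*{Step 2: Local divisor classes}
For $\gamma\in\mathcal U(K_v)$, call a divisor on $C_\gamma$ \emph{good} if it is a sum of $d$ distinct $K_v$-points whose images in $X$ lie in $U_v$. Since $d>2g-2$, the map from the $d$-th fibre power of $\mathcal C$ to $\Pic^d_{\mathcal C/\mathcal U}$ is smooth at tuples of distinct points. Hence the classes of good divisors form an open subset
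\[\mathcal G_v\subset\Pic^d_{\mathcal C/\mathcal U}(K_v).\]
If $v$ is not real, $\mathcal G_v$ contains the class of $d\tilde x_v$ by Lemma \ref{lem:nonreal}.

Let $v$ be real, and let $J$ be as in Lemma \ref{lem:real} for $C_v$. Any $d$ distinct real points near $\tilde x_v$ form a good divisor, so the open set $O=\{j\in J: d\tilde x_v+j\in\mathcal G_v\}$ is nonempty. The lemma gives one integer $R$, common to all real places of $S$, and points $Q'_v,Q''_v\in C_v(\CC)$ such that
\begin{equation}\label{eq:real}
d\tilde x_v+R([Q'_v]-[Q''_v])\in\mathcal G_v.
\end{equation}
By choosing $Q''_v$ and $W$ suitably, we may assume two further things. First, the images $x'_v,x''_v$ of these points in $X$ are not real and do not lie in $\Sigma_v$. Second, their images in $\PP^1$ are not real and define closed points distinct from each other and from the $\alpha_y$.

Apply Proposition \ref{pro:limit}(2) to $(x'_v)$ and to $(x''_v)$, with the same points $y_v$. We obtain limit cycles $e',w',e'',w''$ such that $e'-w'-e''+w''$ equals $[x'_v]-[x''_v]$ at the real places and $0$ at the others. These four cycles are supported on $\Sigma_v$, except that $[x'_v]$ occurs once in $e'_v$ and $[x''_v]$ occurs once in $e''_v$. Lift these two exceptional points to $[Q'_v]$ and $[Q''_v]$.

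Add $e',w',e'',w''$ to the list of the $e^i$, with coefficients $R,-R,-R,R$. The degrees now add up to at most $c_1$. By \eqref{eq:lift} and \eqref{eq:real}, the enlarged list satisfies
\begin{equation}\label{eq:good}
\sum_in_i\tilde e^i_v\in\mathcal G_v\qquad\text{for all }v\in S.
\end{equation}

\subsection*{Step 3: A global curve through the cycles}
Represent each $e^i$ as in \eqref{eq:rep}, and take the product over $i$. We get an \'etale algebra $A_v=\prod_iA^i_v$ of degree at most $c_1$ and a point of $X(A_v)$, which we denote by $q_v$. The chosen lifts define $a_v\in A_v$ with $(a_v,q_v)\in C_v(A_v)$.

The element $a_v$ need not generate $A_v$, so we perturb it. Let $\theta_v$ generate $A_v$, and put $a_v(\eta)=a_v+\eta\theta_v$ for small $\eta\in K_v^*$. This element is a generator. There is thus a unique polynomial map $\rho_\eta$, of degree less than $\dim A_v$, such that
\[(\gamma_v+\rho_\eta)(a_v(\eta))=\pi(q_v).\]

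We claim that $\rho_\eta=O(\eta)$. Apply Lagrange's formula at the geometric points of $\mathrm{Spec}\,A_v$. At a point lifted to some $\tilde y$, the value to be interpolated is $O(\eta^{c_1})$ by \eqref{eq:flat}. The corresponding denominator has the order of $\eta^{\mu-1}$, where $\mu\leq c_1$ is the number of geometric points at which $a_v$ takes the same value. At the remaining points, the value is $O(\eta)$ and $\mu=1$. This proves the claim.

Fix a small $\eta$ at each place. By \eqref{eq:rep}, there are an \'etale $K$-algebra $A=\prod_iA^i$ and a point $q\in X(A)$ as close as we wish to the $q_v$. Choose $\alpha\in A$ close to the $a_v(\eta)$; it generates $A$. The maps $\gamma$ of degree at most $M$ with $\gamma(\alpha)=\pi(q)$ form an affine space over $K$. By continuity of interpolation, this space has a $K_v$-point close to $\gamma_v+\rho_\eta$ for each $v\in S$. By weak approximation, it has a $K$-point $\gamma$ close to all of these.

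We have thus found $\gamma\in\mathcal U(K)$ and $(\alpha,q)\in C_\gamma(A)$ arbitrarily close to $\gamma_v$ and $(a_v,q_v)$ for all $v\in S$. Let $E^i$ be the divisor on $C_\gamma$ defined by the $A^i$-component of this point. Put $E=\sum_in_iE^i$, a divisor of degree $d$ defined over $K$. Its class in $\Pic^d_{\mathcal C/\mathcal U}(K_v)$ depends continuously on $(\gamma,\alpha,q)$. By \eqref{eq:good} and the openness of $\mathcal G_v$, we may assume that this class lies in $\mathcal G_v$ for all $v\in S$.

\subsection*{Step 4: The linear system}
Since $d>2g$, the linear system $|E|$ is a projective space over $K$ of dimension $d-g$, without base points. By Step 3, the good divisors form a nonempty open subset of $|E|(K_v)$ for each $v\in S$.

The universal divisor over $|E|$ is a projective bundle over $C_\gamma$, so it is irreducible. By Hilbert's irreducibility theorem with weak approximation \cite{Eke}, there is an integral divisor $D\in|E|(K)$ that is good at every $v\in S$. Then $D=\mathrm{Spec}\,L$ for a field $L$ of degree $d$ that is totally split at $S$. The composite $D\to C_\gamma\to X$ is the required point.
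\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $N$ and $c_0$ from Proposition \ref{pro:limit}, and write $Nx_v-(N/\delta)z_0=e_v-w$. Let $d\geq d_1(n,\delta,2c_0+\delta)$ be a multiple of $N$. Then
\[dx_v=\frac dN\,e_v-\frac dN\,w+\frac d\delta\,z_0,\]
and Proposition \ref{pro:main} applies.
\end{proof}

\section{The obstruction in large degree}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By (R2), every point near $x_v$ is rationally equivalent to $x_v$. The trace of an approximating point therefore gives the class required in (2). This proves that (1) implies (2).

Conversely, let $a$, $T$ and $\Xi_v$ be as in Lemma \ref{lem:bounded}, and let $N$ be as in Proposition \ref{pro:limit}. Consider the triples $(r,T',(\xi_v)_{v\in T'})$, with $1\leq r\leq N$, $T'\subset T$ and $\xi_v\in\Xi_v$, for which some zero-cycle $z$ of degree $r$ on $X$ is rationally equivalent to $r\xi_v$ on $X_v$ for all $v\in T'$. There are finitely many such triples. For each of them fix such a $z$, together with morphisms from $\PP^1_{K_v}$ to symmetric powers of $X_v$ that realize these equivalences. These choices depend only on $X$.

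Now let $d$, $S$ and $(x_v)$ satisfy (2), and write $d=lN+r$ with $1\leq r\leq N$. Since $Nx_v\sim(N/\delta)z_0$, the classes of the $rx_v$ come from a single class of degree $r$ on $X$. Put $T'=S\cap T$, and join $x_v$ to a point $\xi_v\in\Xi_v$ for $v\in T'$. Then $(r,T',(\xi_v))$ is one of our triples. Let $z$ be the cycle fixed for it.

For each $v\in S$ we construct a morphism $F_v$ from $\PP^1_{K_v}$ to a symmetric power of $X_v$ with
\[F_v(0)-F_v(\infty)=rx_v-z.\]
For $v\in T'$, add $r$ copies of the curve joining $x_v$ to $\xi_v$ to the equivalence fixed above. For $v\notin T$, write $z=\sum m_PP$ on $X_v$. By Lemma \ref{lem:bounded}(1), join $x_v$ to $P$ over $K_v(P)$ by a curve of degree at most $a$, and exchange $0$ and $\infty$ if $m_P<0$. Then add up all conjugates of these curves with multiplicities $|m_P|$.

In both cases, the symmetric power and the degree of $F_v$ are bounded in terms of $X$. So all the $F_v$ are $K_v$-points of one $K$-scheme of finite type $B$, parametrizing morphisms from $\PP^1$ to symmetric powers of $X$, which does not depend on $d$, $S$ or $(x_v)$. By Lemma \ref{lem:pad}, the family $(rx_v-z)$ is a difference of two limit cycles of bounded degree. The cycle $z$ is a difference of effective cycles of bounded degree. The family $(lNx_v)$ is treated by Proposition \ref{pro:limit}(1).

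Altogether, $(dx_v)$ is an integral combination of limit cycles whose degrees add up to at most a constant $c=c(X)$. Proposition \ref{pro:main} gives (1) for $d\geq d_0:=d_1(n,\delta,c)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Let $z$ be a zero-cycle of degree $1$. For $v\notin T$, Lemma \ref{lem:bounded}(1) shows, as above, that $x_v\sim z$ on $X_v$. Thus $dz$ satisfies condition (2) of Theorem \ref{thm:B}, which proves (1).

Let $(x_v)$ lie in the Brauer--Manin set. Conjecture $(E)$, in the form \cite[Conj.~1.2]{HW20}, gives a class $z\in\CH_0(X)$ that equals $x_v$ at the finite places, and equals $x_v$ modulo norms from $\CC$ at the infinite places. It has degree $1$. Zero-cycles of degree $0$ on $X_\CC$ are rationally trivial by (R1), so $z$ equals $x_v$ at the infinite places too. Apply Theorem \ref{thm:B} with the class $dz$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
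Embed $G$ in $\SL_m(\Q)$, and let $X$ be a smooth projective compactification of $V=\SL_m/G$ over $\Q$. It is unirational, hence rationally connected. For every field $k\supset\Q$, the map $V(k)\to\mathrm H^1(k,G)$ is surjective, and it is locally constant when $k$ is local \cite[\S1.2]{Har}.

For each conjugacy class of $G$, add to $S$ a new finite place $v$ prime to $|G|$, with an unramified $\phi_v$ sending the Frobenius element into that class. For $v\in S$, let $U_v\subset V(K_v)$ be the nonempty open set of points with class $\phi_v$, and choose $x_v\in U_v$.

Apply Theorem \ref{thm:A} to $X_K$, whose dimension and degree do not depend on $K$. We get a field $L$ and a point of $V(L)$, hence a homomorphism $\Gal(L)\to G$ with the prescribed local behaviour. Its image meets every conjugacy class, so it is surjective.

Suppose that no finite place of $S$ divides $|G|$. Complete $(x_v)$ to an adelic point by taking the image of $1\in\SL_m$ outside $S$. By \cite[\S6]{Luc}, every element of the Brauer group of $X_K$ is constant on $V(K_v)$ when $v$ is archimedean or prime to $|G|$. So this adelic point lies in the Brauer--Manin set. The variety $X_K$ satisfies $(E)$ by \cite[Thm.~A]{HW20}, and Corollary \ref{cor:C}(2) gives the last assertion.
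\end{proof}

\begin{rem}
The last assertion of Theorem \ref{thm:D} fails at the places dividing $|G|$. For the $p$-groups of \cite[\S5]{DLN}, let $S$ be the set of places above $p$. There are points $x_v$ and a $p$-primary Brauer class $\beta$, vanishing on the local zero-cycles outside $S$, with $\sum_{v\in S}\mathrm{inv}_v\,\beta(x_v)\neq0$. By reciprocity, approximability in degree $d$ forces $d$ to kill this sum, and hence $p\mid d$.
\end{rem}

\end{document}
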